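\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate,thmtools,thm-restate}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{thm}
\declaretheorem[name=Lemma,sibling=thm]{lemma}
\declaretheorem[name=Corollary,sibling=thm]{cor}
\declaretheorem[name=Claim,numberwithin=thm]{claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}

\title{Bilipschitz Extension from Separated Nets in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show that, for every $d\geq2$, each $L$-bilipschitz mapping $\Z^d\to\R^d$ is the restriction of a $C(d,L)$-bilipschitz homeomorphism of $\R^d$, and that the same holds for arbitrary separated nets. This settles a problem of Alestalo, Trotsenko and V\"ais\"al\"a, previously solved only in the plane. For $d=2$ we reduce the bound $10^{20000}L^{6000}$ of Dymond and Kalu\v{z}a to $O(L^5)$. We also prove that in no dimension $d\geq 2$ can the bound grow more slowly than $L^3$.
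\end{abstract}

\section{Introduction.}

By Kirszbraun's theorem~\cite{Kir}, a Lipschitz mapping from a subset of $\R^d$ to $\R^d$ extends to the whole space at no cost in its constant. Bilipschitz mappings are more rigid. A bilipschitz self-mapping of $\R^d$ is a homeomorphism, so it cannot, for instance, fix a sphere and carry its centre to the exterior. For discrete domains and $d\geq2$ this kind of obstruction disappears, because any finite configuration can be moved onto any other of the same size. The question is then whether infinitely many such rearrangements can be made at a bounded cost.

In 2003, Alestalo, Trotsenko and V\"ais\"al\"a~\cite[4.4]{ATV} asked the following, both for $X=\Z^d$ and for a general separated net $X\subseteq\R^d$.
\begin{center}
\emph{Does every $L$-bilipschitz mapping $X\to\R^d$ have a bilipschitz extension to $\R^d$, with a constant that depends on the mapping only through $L$?}
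\end{center}
Navas~\cite[Problem~2.6.1]{Adi} raised the case of $\Z^2$ again in 2015. Dymond and Kalu\v{z}a~\cite{DK2} answered the question positively for $d=2$; for $\Z^2$ their extension is $10^{20000}L^{6000}$-bilipschitz. In~\cite{DKd} they showed that general nets can be reduced to $\Z^d$, and they reduced the case $d\geq3$ to two conjectures about hyperplanes. To our knowledge, that case has remained open and the planar bound has not been improved. For mappings of a line or a circle into the plane, Kovalev~\cite{KovL,KovC} obtained extensions with constants linear in $L$. We know of no earlier result ruling out a linear bound for the lattice.

In this article we solve the problem in all dimensions, and we show that the optimal planar bound lies between constant multiples of $L^3$ and $L^5$. We do not use extension to or from hyperplanes. Instead we draw on two other bodies of work.

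The first is Sullivan's deformation theory of Lipschitz embeddings~\cite{Sul,TV}. In his collection of problems, Petrunin~\cite[`Quasi-isometry of a Euclidean space']{Pet} states that every quasi-isometry of $\R^d$ is at bounded distance from a bilipschitz homeomorphism. He sketches a proof which finds local approximations by compactness and glues them by Sullivan's theorem. Section~\ref{s:approx} follows this strategy. We supply a full proof, with a finiteness argument that makes the constants uniform, and deduce the extension theorem. This consequence appears to have gone unnoticed.

The second is graph drawing. Drawings of planar graphs with prescribed vertex positions were studied by Pach and Wenger~\cite{PW}, and their length by Chan, Hoffmann, Kiazyk and Lubiw~\cite{CHKL}, from whom we take the idea of drawing close to a short tree. Section~\ref{s:redraw} rests on a device from simultaneous embedding~\cite{Bra,EK}: order one graph horizontally and the other vertically. Matou\v{s}ek, Sedgwick, Tancer and Wagner~\cite{MSTW} used such embeddings to untangle systems of curves, and our Lemma~\ref{l:redraw} is a variant of their planar result.

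\subsection*{Main Results and Strategy.}
Our first result answers the question above.
\begin{thm}\label{t:main}
Let $d\geq2$, $L\geq1$, $r,R>0$ and let $X\subseteq\R^d$ be an $r$-separated $R$-net. Every $L$-bilipschitz mapping $f\colon X\to\R^d$ has a bilipschitz extension $F\colon\R^d\to\R^d$ whose constant is bounded in terms of $d$, $L$ and $R/r$ only.
\end{thm}
The proof uses compactness and yields no explicit bound. In the plane, an independent argument gives one.
\begin{thm}\label{t:plane}
There is an absolute constant $C$ such that every $L$-bilipschitz mapping $f\colon\Z^2\to\R^2$ has a $CL^5$-bilipschitz extension $F\colon\R^2\to\R^2$.
\end{thm}
By \cite[Theorem~1.1]{DKd}, an increasing bound $p(L)$ for $\Z^2$ implies the bound $96\,p(24\sqrt2\cdot96^3R^2L)$ for $1$-separated $R$-nets in $\R^2$. Rescaling gives the following.
\begin{cor}
For $d=2$, the extension in Theorem~\ref{t:main} can be chosen $C(R/r)^{10}L^5$-bilipschitz, with $C$ absolute.
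\end{cor}
In the opposite direction, Section~\ref{s:lower} shows that Kovalev's linear bounds have no analogue for lattices.
\begin{restatable}{thm}{restatelower}\label{t:lower}
For all $d\geq2$ and $L\geq1$ there is an $L$-bilipschitz mapping $f\colon\Z^d\to\R^d$ such that every continuous injective extension $F\colon\R^d\to\R^d$ of $f$ satisfies $\lip(F)\geq L^3/(400\sqrt d)$.
\end{restatable}
We do not determine the optimal planar exponent within $[3,5]$, nor whether a polynomial bound holds for $d\geq3$.

We now state the tools behind Theorems~\ref{t:main} and~\ref{t:plane} and derive these theorems from them. For Theorem~\ref{t:main} we first find a homeomorphism which is correct up to a bounded error.
\begin{restatable}{thm}{restateapprox}\label{t:approx}
For all $d\geq2$ and $L\geq1$ there is $K=K(d,L)$ with the following property. If $X\subseteq\R^d$ is an $R$-net and $f\colon X\to\R^d$ is $L$-bilipschitz, then there is a $K$-bilipschitz mapping $H\colon\R^d\to\R^d$ with $\norm{H(x)-f(x)}\leq KR$ for all $x\in X$.
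\end{restatable}
The error is then removed by moving points individually, in a bounded number of batches. This idea already appears in \cite{DKd}.
\begin{restatable}{lemma}{restatecorrect}\label{l:correct}
Let $d\geq2$, $s,\tau>0$, $X\subseteq\R^d$ and let $\psi\colon X\to\R^d$ be injective. Suppose that $X$ and $\psi(X)$ are $s$-separated and $\norm{\psi(x)-x}\leq\tau s$ for all $x\in X$. Then $\psi$ has a bilipschitz extension $\Psi\colon\R^d\to\R^d$ whose constant is bounded in terms of $d$ and $\tau$.
\end{restatable}
\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $K$ and $H$ from Theorem~\ref{t:approx}; we may assume $K\geq L$. The sets $H(X)$ and $f(X)$ are $r/K$-separated, and $\psi:=f\circ H^{-1}$ moves each point of $H(X)$ by at most $KR$. Lemma~\ref{l:correct}, with $\tau=K^2R/r$, extends $\psi$ to $\Psi$. Put $F:=\Psi\circ H$.
\end{proof}

For Theorem~\ref{t:plane} we count crossings rather than compose metric estimates. Let $\Gamma:=(\R\times\Z)\cup(\Z\times\R)$, regarded as a graph with vertex set $\Z^2$. A \emph{tile} is a square $z+[-\frac12,\frac12]^2$ with $z\in\Z^2$. An \emph{$(A,B)$-drawing} is a piecewise linear homeomorphism $\phi$ of $\R^2$ with $\phi(\Z^2)\subseteq\Z^2$ such that
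\begin{enumerate}[(i)]
\item $\phi(\Gamma)$ avoids the corners of tiles and meets their sides only in crossings,
\item the image of each edge of $\Gamma$ contains at most $A$ of these crossings, and
\item each side of a tile contains at most $B$ of them.
\end{enumerate}
The main planar construction, in Section~\ref{s:draw}, is the following.
\begin{restatable}{thm}{restatedraw}\label{t:draw}
Let $f\colon\Z^2\to(2\Z+1)^2$ satisfy $\norm{x-y}\leq\norm{f(x)-f(y)}\leq D\norm{x-y}$ for all $x,y\in\Z^2$. Then $f$ extends to a $(CD^3,CD^2)$-drawing, where $C$ is absolute.
\end{restatable}
In Section~\ref{s:straight} we convert crossing numbers into Lipschitz constants, losing only a constant factor.
\begin{restatable}{thm}{restatestraight}\label{t:straight}
For every $(A,B)$-drawing $\phi$ there is a homeomorphism $F$ of $\R^2$ with $F=\phi$ on $\Z^2$, $\lip(F)\leq CA$ and $\lip(F^{-1})\leq CB$, where $C$ is absolute.
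\end{restatable}
\begin{proof}[Proof of Theorem~\ref{t:plane}]
The set $10Lf(\Z^2)$ is $10$-separated, and each of its points is within $\sqrt2$ of $(2\Z+1)^2$. By Lemma~\ref{l:snap} below, a $2$-bilipschitz homeomorphism $\Theta$ of $\R^2$ maps it into $(2\Z+1)^2$. Then $\Theta\circ(10Lf)$ satisfies the hypothesis of Theorem~\ref{t:draw} with $D=20L^2$. By Theorems~\ref{t:draw} and~\ref{t:straight} it extends to a homeomorphism $F_0$ with $\lip(F_0)\leq CL^6$ and $\lip(F_0^{-1})\leq CL^4$. The mapping $F:=(10L)^{-1}\Theta^{-1}\circ F_0$ extends $f$ and is $20CL^5$-bilipschitz.
\end{proof}

\section{Preliminaries.}
\subsection*{Basic notation and facts.}
We write $\norm{\cdot}$ for the euclidean norm and $B(x,r)$ for open balls. A set $X\subseteq\R^d$ is \emph{$r$-separated} if its points are at mutual distance at least $r$. It is an \emph{$R$-net} if every point of $\R^d$ is within distance $R$ of a point of $X$. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. By invariance of domain, a proper continuous injection $\R^d\to\R^d$ is a homeomorphism onto $\R^d$.

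A \emph{disc} is a closed region of the plane bounded by a simple polygon. A \emph{crosscut} of a disc is a simple polygonal arc in it which meets the boundary exactly in its two endpoints. A \emph{star} consists of an interior point, its centre, and finitely many otherwise disjoint polygonal arcs, its legs, which join the centre to the boundary and meet the boundary only at their ends. A \emph{crossing} of two arcs is an isolated common point at which one passes from one side of the other to the opposite side. We abbreviate `piecewise linear' to PL.

We use the PL Schoenflies theorem (see \cite{Moi}): every PL homeomorphism between the boundaries of two discs extends to a PL homeomorphism of the discs. Applying it to one arc at a time gives the following.
\begin{itemize}
\item[(S)] Consider two finite systems in a disc, each consisting of pairwise disjoint crosscuts and at most one star, disjoint from them. If corresponding members have the same endpoints on the boundary, then a PL homeomorphism of the disc, fixing the boundary pointwise, maps each member of the first system onto the corresponding member of the second, centre to centre.
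\end{itemize}

\subsection*{Lipschitz and bilipschitz mappings.}
The Lipschitz constant of $f$ is denoted by $\lip(f)$. An injective mapping is \emph{$L$-bilipschitz} if $\lip(f)\leq L$ and $\lip(f^{-1})\leq L$.
\begin{lemma}\label{l:snap}
Let $X\subseteq\R^d$ be $s$-separated and let $\norm{y_x-x}\leq s/4$ for $x\in X$. Then there is a $2$-bilipschitz homeomorphism $\Theta$ of $\R^d$ with $\Theta(x)=y_x$ for all $x\in X$.
\end{lemma}
\begin{proof}
The mapping $x\mapsto y_x-x$ is $\frac12$-Lipschitz. Extend it to a $\frac12$-Lipschitz $u\colon\R^d\to\R^d$ by Kirszbraun's theorem and put $\Theta:=\id+u$.
\end{proof}

\paragraph{Extensions.}
The next theorem is due to Sullivan~\cite{Sul}. A detailed proof is in \cite[Section~3]{TV}, and the formulation below follows \cite[Section~2]{Ala}. It holds in every dimension, including four. It is important that $\delta$ does not depend on the bilipschitz constants of $u$.
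\begin{thm}[Sullivan]\label{t:sullivan}
Let $U\subseteq\R^d$ be bounded and open, $E\subseteq U$ be compact and $\eps>0$. There is $\delta>0$ such that for every injective, locally bilipschitz $u\colon U\to\R^d$ with $\sup_U\norm{u-\id}\leq\delta$ there is a bilipschitz homeomorphism $\hat u$ of $\R^d$ with $\hat u=u$ on $E$, $\hat u=\id$ outside $U$ and $\sup\norm{\hat u-\id}\leq\eps$.
\end{thm}
We also need Kovalev's theorem \cite[Theorem~1.1]{KovC}, in the form for squares recorded in \cite[Section~2]{DK2}.
\begin{thm}[Kovalev]\label{t:kovalev}
Every $L$-bilipschitz mapping $\partial[0,1]^2\to\R^2$ has a $CL$-bilipschitz extension $[0,1]^2\to\R^2$.
\end{thm}

\paragraph{Gluing of maps.}
\begin{lemma}\label{l:glue}
Let $\mc A$ be a locally finite closed cover of $\R^d$ and let $F\colon\R^d\to\R^d$ be $K$-Lipschitz on each member of $\mc A$. Then $F$ is $K$-Lipschitz.
\end{lemma}
\begin{proof}
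A segment $[x,y]$ meets only finitely many members. Move from $x$ to the last point of the segment in a member containing $x$. Unless this point is $y$, it lies in a member which contains later points, and we repeat. No member is used twice, so we reach $y$. Sum the Lipschitz estimates over the steps.
\end{proof}

\section{Approximation by a bilipschitz homeomorphism.}\label{s:approx}
This section is devoted to the following theorem.
\restateapprox*
Theorem~\ref{t:sullivan}, as stated, does not bound the bilipschitz constant of $\hat u$. We therefore arrange to apply it to only finitely many mappings, all determined by $d$ and $L$.
\begin{proof}
Let $N:=2^d$, let $Z_1,\dots,Z_N$ be the cosets of $2\Z^d$ in $\Z^d$, and set
\[
Q_z(t):=z+(-t,t)^d,\qquad V_k(t):=\bigcup_{z\in Z_1\cup\dots\cup Z_k}Q_z(t).
\]
Put $\lambda:=1/(8N)$, $t_k:=1-2k\lambda$ and $t_k':=t_k-\lambda$. Then $t_N=3/4$, so $V_N(t_N)=\R^d$. For $k<N$ and $z\in Z_{k+1}$ let
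\[
U_z:=V_k(t_k)\cap Q_z(t_k),\qquad E_z:=\overline{V_k(t_k')}\cap\overline{Q_z(t_k')}.
\]
The set $E_z$ is a compact subset of $U_z$, and the pair $(U_z-z,E_z-z)$ depends only on $k$.

We choose tolerances backwards, starting with $\eps_N:=\lambda/(4L)$. Given $\eps_{k+1}$, let $\delta_k$ be provided by Theorem~\ref{t:sullivan} for this pair and $\eps=\eps_{k+1}/(2L)$, and put $\eps_k:=\min\{\delta_k/(2L),\eps_{k+1}/2\}$.

For $\eta\geq0$, let $\mc C(\eta)$ be the set of $L$-Lipschitz mappings $g\colon\R^d\to\R^d$ such that
\begin{equation}\label{e:coarse}
\norm{g(x)-g(y)}\geq\norm{x-y}/L-\eta\qquad\text{for all }x,y\in\R^d.
\end{equation}
Thus $\mc C(0)$ consists of the $L$-bilipschitz homeomorphisms of $\R^d$.
\begin{claim}\label{c:models}
There are $\eta\in(0,\eps_1]$ and a finite set $\mc F_1\subseteq\mc C(0)$ such that every $g\in\mc C(\eta)$ with $g(0)\in[0,1]^d$ is within $\eps_1$ of a member of $\mc F_1$, uniformly on $[-1,1]^d$.
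\end{claim}
\begin{proof}
By the Arzel\`a--Ascoli theorem there is a finite $\mc F_1\subseteq \mc C(0)$ which approximates each $g\in\mc C(0)$ with $g(0)\in[0,1]^d$ to within $\eps_1/2$ on $[-1,1]^d$. If no $\eta$ worked, there would be counterexamples $g_n\in\mc C(1/n)$. A subsequence would converge locally uniformly to a member of $\mc C(0)$, a contradiction.
\end{proof}
All choices so far depend only on $d$ and $L$. Now let $f$ be given. Conjugating by a dilation, we may assume that $R=\eta/(4L)$. Let $g$ be an $L$-Lipschitz extension of $f$ to $\R^d$. Comparing $x,y$ with nearby points of $X$ gives $\norm{g(x)-g(y)}\geq\norm{x-y}/L-4LR$, so $g\in\mc C(\eta)$. For $z\in\Z^d$ choose $w_z\in\Z^d$ with $g(z)-w_z\in[0,1]^d$. By Claim~\ref{c:models} there is $\tilde h_z\in\mc F_1$ such that $h_z(x):=w_z+\tilde h_z(x-z)$ is within $\eps_1$ of $g$ on $Q_z(1)$.

\begin{claim}
For $k=1,\dots,N$ there are a finite family $\mc F_k$ of bilipschitz homeomorphisms of $\R^d$, depending only on $d$ and $L$, and a mapping $H_k\colon V_k(t_k)\to\R^d$ such that
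\begin{enumerate}[(a)]
\item $H_k$ is injective and $\norm{H_k-g}\leq\eps_k$ on $V_k(t_k)$;
\item for each $z\in Z_1\cup\dots\cup Z_k$, the mapping $x\mapsto H_k(z+x)-w_z$ agrees on $Q_0(t_k)$ with a member of $\mc F_k$.
\end{enumerate}
\end{claim}
\begin{proof}
We first note that, by \eqref{e:coarse}, any mapping $H$ within $\eps_N$ of $g$ satisfies
\begin{equation}\label{e:inj}
H(x)=H(y)\quad\Longrightarrow\quad\norm{x-y}\leq L(2\eps_N+\eta)<\lambda.
\end{equation}
Define $H_1:=h_z$ on $Q_z(t_1)$ for $z\in Z_1$. These cubes are at least $4\lambda$ apart, so \eqref{e:inj} shows that $H_1$ is injective. The other assertions for $k=1$ are clear.

Suppose that $H_k$ is defined, with $k<N$. For $z\in Z_{k+1}$ let $u_z:=h_z^{-1}\circ H_k$ on $U_z$. This mapping is injective and locally bilipschitz, and $\norm{u_z-\id}\leq L(\eps_k+\eps_1)\leq\delta_k$.

Its translate $x\mapsto u_z(z+x)-z$ is determined by $\tilde h_z$ and by the following data for those $z'\in Z_1\cup\dots\cup Z_k$ with $\norm{z'-z}_\infty\leq1$: the member of $\mc F_k$ associated with $z'$, and the vector $w_{z'}-w_z$. The latter is an integer vector of length at most $(L+1)\sqrt d$. Hence, as $f$ and $z$ vary, only finitely many translates occur. Apply Theorem~\ref{t:sullivan} once to each of them and translate back. We obtain bilipschitz homeomorphisms $\hat u_z$ with $\hat u_z=u_z$ on $E_z$ and $\norm{\hat u_z-\id}\leq\eps_{k+1}/(2L)$. Define $H'$ on $V_{k+1}(t_k')$ by
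\[
H':=\begin{cases}H_k&\text{on }V_k(t_k'),\\ h_z\circ\hat u_z&\text{on }Q_z(t_k'),\ z\in Z_{k+1}.\end{cases}
\]
The cubes in the second line are pairwise disjoint. Each meets $V_k(t'_k)$ inside $E_z$, where the two formulae agree. On these cubes $\norm{H'-g}\leq\eps_{k+1}/2+\eps_1\leq\eps_{k+1}$.

Let $H_{k+1}$ be the restriction of $H'$ to $V_{k+1}(t_{k+1})$. Suppose that $x\in Q_z(t_{k+1})$ for some $z\in Z_1\cup\dots\cup Z_{k+1}$, and that $H_{k+1}(x)=H_{k+1}(y)$. By \eqref{e:inj}, both points lie in $Q_z(t_k')$, where $H'$ is injective. This proves (a). For (b), add to $\mc F_k$ the finitely many mappings $x\mapsto h_z(\hat u_z(z+x))-w_z$ which can occur.
\end{proof}
The mapping $H:=H_N$ is continuous and injective. It is proper by (a) and \eqref{e:coarse}, so it is a homeomorphism of $\R^d$. By (b), it is $K$-bilipschitz on each cube $z+[-\frac12,\frac12]^d$, with $K$ depending only on $\mc F_N$. Lemma~\ref{l:glue}, applied to $H$ and $H^{-1}$, shows that $H$ is $K$-bilipschitz. Finally, $\norm{H-f}\leq\eps_N=(4L\eps_N/\eta)R$ on $X$, and we enlarge $K$ if necessary.
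\end{proof}

\section{Correction of a bounded displacement.}
Here we prove the second ingredient of Theorem~\ref{t:main}.
\restatecorrect*
\begin{proof}
Rescale so that $s=4\sqrt d$. By Lemma~\ref{l:snap}, there are $2$-bilipschitz homeomorphisms moving $X$ into $2\Z^d$ and $\psi(X)$ into $2\Z^d+e_1$, each point by at most $\sqrt d$. We may therefore assume that $X$ and $\psi(X)$ are disjoint subsets of $\Z^d$ and that $\norm{\psi(x)-x}\leq T:=(4\tau+2)\sqrt d$.

Let $v\in\Z^d$ with $0<\norm v\leq T$. Since $d\geq2$, the open set $(\R^d\setminus\Z^d)\cup\{0,v\}$ is connected. So there is a diffeomorphism $\theta_v$ of $\R^d$, compactly supported in this set, with $\theta_v(0)=v$. There are finitely many $v$. Hence, for some $K$ and some integer $n$ depending only on $d$ and $\tau$, all $\theta_v$ are $K$-bilipschitz and supported in $B(0,n/2)$.

For a coset $Z$ of $n\Z^d$ in $\Z^d$, define $\Psi_Z(y):=x+\theta_{\psi(x)-x}(y-x)$ on each of the disjoint balls $B(x,n/2)$, $x\in X\cap Z$, and $\Psi_Z:=\id$ elsewhere. By Lemma~\ref{l:glue}, $\Psi_Z$ is $K$-bilipschitz. If $x\in X\cap Z$, then $\Psi_Z(x)=\psi(x)$, while both $x$ and $\psi(x)$ are fixed by $\Psi_{Z'}$ for $Z'\neq Z$. Thus the composition of all the $\Psi_Z$, in any order, is a $K^{n^d}$-bilipschitz extension of $\psi$.
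\end{proof}

\section{Redrawing a graph in a disc.}\label{s:redraw}
We turn to the plane. By a \emph{graph in a disc} $\Delta$ we mean a finite loopless plane graph in $\Delta$, with polygonal edges, which meets $\partial\Delta$ only in vertices of degree one. Isolated interior vertices are allowed. The aim of this section is to relocate the interior vertices at will, with a bound on crossings that does not depend on their number.
\begin{lemma}\label{l:redraw}
Let $G$ be a graph in a disc $\Delta$, with interior vertices $p_1,\dots,p_n$. Let $\mc S$ be a finite family of pairwise disjoint crosscuts whose endpoints are not on $G$. Let $q_1,\dots,q_n$ be distinct interior points of $\Delta$ lying on no member of $\mc S$. Then there is a PL homeomorphism $\theta$ of $\Delta$, fixing $\partial\Delta$ pointwise, such that $\theta(p_i)=q_i$ for all $i$ and, for every edge $e$ of $G$ and every $\sigma\in\mc S$, the arcs $\theta(e)$ and $\sigma$ meet in at most $17$ points, all of them crossings.
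\end{lemma}
\begin{proof}
Let $G_1:=G$, and let $G_2$ be the graph with edge set $\mc S$ and isolated vertices $q_1,\dots,q_n$. Fix $b\in\partial\Delta$ lying on neither graph.
\begin{claim}
For $k=1,2$ there is a simple polygonal arc $\alpha_k$ which starts at $b$, otherwise lies in the interior of $\Delta$, and passes through all interior vertices of $G_k$. Apart from these vertices, it meets each edge of $G_k$ in at most two points, which are crossings.
\end{claim}
\begin{proof}
Call the components of $\operatorname{Int}\Delta\setminus G_k$ regions, and call two regions adjacent if they lie on the two sides of an edge. The adjacency graph is connected; take a spanning tree of it. For each pair of regions joined in this tree, mark a point on an edge between them. No edge receives two marks. Assign each mark to the regions on both its sides. Assign $b$, and each interior vertex, to one region whose closure contains it.

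In each region draw a polygonal tree which has the assigned points among its leaves and otherwise lies inside the region. The union of these trees is a tree $T$. It has $b$ and all interior vertices among its leaves, and it otherwise meets $G_k$ only by crossing at the marks. To obtain $\alpha_k$, start at $b$ and walk around $T$, very close to it, touching it only at those leaves which are vertices of $G_k$. Stop just after the last such leaf. Each mark is passed at most twice.
\end{proof}
Thicken $\alpha_k$ to a thin disc $R_k$ which meets $\partial\Delta$ in a short arc $J\ni b$, the same for $k=1,2$. The set $G_k\cap R_k$ consists of short crosscuts, one for each crossing with $\alpha_k$, and of stars centred at the interior vertices. These occur one after another along $R_k$. So there is a PL homeomorphism $\iota_1\colon[0,1]^2\to R_1$, taking the left side to $J$, such that the components of $\iota_1^{-1}(G_1)$ lie in pairwise disjoint vertical slabs. Each component is either a vertical segment of length one, or a star whose legs are straight and end on the top or bottom side. Similarly, there is $\iota_2\colon[0,1]^2\to R_2$, taking the bottom side to $J$, such that $\iota_2^{-1}(G_2)$ consists of horizontal segments of length one and the points $\iota_2^{-1}(q_i)$, in pairwise disjoint horizontal slabs.

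We make two adjustments. First, let $J_0$ be a small arc of $\partial[0,1]^2$ around the corner $(0,0)$. After reflecting the square if necessary, we can alter $\iota_1$ in an empty slab along the left side, and $\iota_2$ in an empty slab along the bottom side, so that both restrict to the same homeomorphism $J_0\to J$. Second, the centre of a star can be moved to any interior point of its slab, keeping its legs straight and their ends fixed. The vertical slab of $p_i$ meets the horizontal slab of $q_i$, so we can arrange that $\iota_1^{-1}(p_i)=\iota_2^{-1}(q_i)$ for all $i$.

Define $\theta:=\iota_2\circ\iota_1^{-1}$ on $R_1$ and $\theta:=\id$ on $\partial\Delta$; these agree on $J$. In the square, an edge $e$ contributes at most four non-horizontal segments and a crosscut $\sigma$ at most two horizontal ones. So $\theta(e)$ and $\sigma$ have at most $8$ common points in $R_2$, all crossings.

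It remains to extend $\theta$ between the discs $\Delta_k:=\overline{\Delta\setminus R_k}$. It already maps $\partial\Delta_1$ homeomorphically onto $\partial\Delta_2$. The set $G_k\cap\Delta_k$ consists of pairwise disjoint crosscuts, at most three from each edge. The $\theta$-images of the endpoints of the first system are distinct from the endpoints of the second. Identify $\Delta_2$, by a PL homeomorphism, with a convex polygon in which all these points are pairwise non-adjacent corners. By (S), we may choose the identification so that the second system consists of straight chords. Again by (S), we may extend $\theta$ so that the first system is also mapped to straight chords. This adds at most $9$ crossings of $\theta(e)$ with $\sigma$.
\end{proof}

\section{Drawing the grid through prescribed points.}\label{s:draw}
In this section we prove the following.
\restatedraw*
We first divide the target into cells, each containing $O(D^2)$ of the points $f(x)$. A bounded number of applications of Lemma~\ref{l:redraw} brings every vertex into the right cell. One more application puts it in the right place.
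\begin{proof}
Note that $D\geq2$. Let $f_0(x):=f(x)-(1,1)\in(2\Z)^2$. Extend $f_0$ to $\Gamma$ by mapping each edge onto a shortest path in the doubled grid $2\Gamma$. These paths have length at most $\sqrt2D$, so comparison with nearby vertices gives
\begin{equation}\label{e:f0}
\norm{f_0(a)-f_0(b)}\geq\norm{a-b}-7D\qquad\text{for all }a,b\in\Gamma.
\end{equation}
Let $m:=\lceil10D\rceil$ and $M:=3m$. The rectangles
\[
[0,2M]\times[0,M]+(2Mi+Mj,Mj),\qquad i,j\in\Z,
\]
will be called \emph{bricks}. Their boundaries form a $3$-regular graph $\Lambda_0\subseteq\Gamma$, isomorphic to the hexagonal lattice. We call its vertices, the points of $M\Z^2$, \emph{nodes}, and its edges, which are segments of length $M$, \emph{links}. Two bricks are \emph{adjacent} if they share a link.

\begin{claim}\label{c:wall}
There is a PL homeomorphism $h$ of $\R^2$ such that, for every brick $\beta$,
\begin{enumerate}[(a)]
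\item $h(\partial\beta)\subseteq f_0(\{a\in\Gamma\colon\dist(a,\beta)\leq2M\})$;
\item if $x\in\Z^2$ and $f(x)\in h(\beta)$, then $\dist(x,\beta)\leq3M$.
\end{enumerate}
\end{claim}
\begin{proof}
Divide each link $\ell$ into three closed segments of length $m$. Let $P_\ell$ be the middle one, and for a node $v$ let $S_v$ be the union of the three segments containing $v$. Any two of the sets $P_\ell$, $S_v$ are at distance at least $m>7D$, except for the pairs $P_\ell,S_v$ with $v\in\ell$. By \eqref{e:f0}, their images under $f_0$ are connected subgraphs of $2\Gamma$ which are pairwise disjoint, with the same exceptions.

For each link $\ell=[v,w]$ choose a shortest path in $f_0(P_\ell)$ from $f_0(S_v)$ to $f_0(S_w)$. It meets these two sets only at its ends. Three such paths arrive at $f_0(S_v)$, at distinct vertices. Join these vertices by a minimal tree in $f_0(S_v)$; this is a tripod, one of whose legs may be trivial. The paths and tripods together are the image of a PL embedding $h\colon\Lambda_0\to2\Gamma$ with
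\[
h(\ell)\subseteq f_0(S_v\cup P_\ell\cup S_w)\qquad\text{for each link }\ell=[v,w].
\]
This gives (a), and by \eqref{e:f0} the embedding is proper.

Let $\Delta_\beta$ be the disc bounded by $h(\partial\beta)$. The set $h(\Lambda_0\setminus\partial\beta)$ is connected and unbounded and misses $h(\partial\beta)$, so it lies outside $\Delta_\beta$. Hence the interiors of the discs $\Delta_\beta$ are distinct components of $\R^2\setminus h(\Lambda_0)$. Extend $h$ to a PL homeomorphism $\beta\to\Delta_\beta$ on each brick. The result is continuous and injective. It is proper because the discs have uniformly bounded diameters. So it is a homeomorphism of $\R^2$.

For (b), suppose that $\dist(x,\beta)>3M$. There is a ray $\rho\subseteq\Gamma$ from $x$ along which the distance to $\beta$ does not decrease. By (a) and \eqref{e:f0}, $\dist(f_0(\rho),\partial\Delta_\beta)\geq M-7D>2$. Thus the unbounded connected set $[f(x),f_0(x)]\cup f_0(\rho)$ misses $\partial\Delta_\beta$, and so $f(x)\notin\Delta_\beta$.
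\end{proof}

We call the discs $\Delta_\beta=h(\beta)$ \emph{cells} and write $\Lambda:=h(\Lambda_0)$. Since $\Lambda\subseteq2\Gamma$, each point $f(x)$ is interior to a cell. Say that a PL homeomorphism $\phi$ of $\R^2$ is \emph{$k$-tame} if
\begin{itemize}
\item $\phi(\Z^2)$ misses $\Lambda$, and $\phi(\Gamma)$ misses the $h$-images of the nodes;
\item for each edge $e$ of $\Gamma$, the arc $\phi(e)$ meets $\Lambda$ in at most $k$ points, all crossings;
\item $\phi(e)$ meets $\Delta_\beta$ only if $\dist(e,\beta)\leq kM$.
\end{itemize}

\begin{claim}\label{c:route}
For some absolute constant $k$ there is a $k$-tame $\phi_1$ such that $\phi_1(x)$ and $f(x)$ lie in the same cell for every $x\in\Z^2$.
\end{claim}
\begin{proof}
The mapping $\phi_0(a):=h(a+(\frac12,\frac12))$ is $1$-tame. By Claim~\ref{c:wall}(b), each $x\in\Z^2$ admits a walk through adjacent cells, from the cell of $\phi_0(x)$ to that of $f(x)$, whose length is at most an absolute constant $k_0$. Fix these walks. The adjacency graph of the cells is $6$-regular, so greedy colouring partitions its edges into $11$ matchings. We perform $11k_0$ rounds, using the matchings cyclically. In each round, a vertex takes the next step of its walk if that step belongs to the current matching, and otherwise stays in its cell. At the end, every walk has been completed.

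To realise one round, suppose that the current homeomorphism $\phi$ is $j$-tame. For each matched pair of cells, let $\Delta$ be their union, which is a disc, and let $\sigma$ be their common arc. Apply Lemma~\ref{l:redraw} to the graph $\phi(\Gamma)\cap\Delta$ and $\mc S=\{\sigma\}$, choosing for the vertices any distinct new positions in the interiors of the required cells. The discs have disjoint interiors. So the resulting mappings, extended by the identity, form a PL homeomorphism $\theta$ of the plane.

Each arc $\phi(e)$ is cut by the boundaries of the discs into at most $j+1$ pieces. Hence $\theta(\phi(e))$ crosses $\Lambda$ at most $j+17(j+1)$ times. It meets only cells equal or adjacent to those met by $\phi(e)$, and bricks have diameter less than $3M$. Therefore $\theta\circ\phi$ is $(18j+17)$-tame. As the number of rounds is absolute, the claim follows.
\end{proof}
We may assume that $\phi_1(\Gamma)\cap\Lambda$ misses $\frac12\Z^2$. Indeed, we can slide these points slightly along $\Lambda$ and extend the motion to each cell by the Schoenflies theorem.

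\begin{claim}\label{c:thin}
Each cell $\Delta$ contains a disc $\Delta'$ with the following properties.
\begin{enumerate}[(a)]
\item The interior of $\Delta'$ contains $f(\Z^2)\cap\Delta$.
\item $\Delta'$ contains no corner of a tile. The sides of tiles meet it in at most $CD^3$ pairwise disjoint crosscuts, whose endpoints on $\partial\Delta$ belong to $\frac12\Z^2$. Over all cells, each side contains at most two such crosscuts.
\item Some PL homeomorphism of $\Delta$, fixing $\partial\Delta$ pointwise, takes $\phi_1(\Gamma)\cap\Delta$ to a graph in $\Delta'$ whose boundary vertices are exactly the points of $\phi_1(\Gamma)\cap\partial\Delta$.
\end{enumerate}
\end{claim}
\begin{proof}
Write $\Delta=\Delta_\beta$. Let $\Gamma_\beta$ be the part of $\Gamma$ within $\ell_\infty$-distance $3M$ of $\beta$. Add to $f_0(\Gamma_\beta)$ a path of two edges of $\Gamma$ from $f_0(x)$ to $f(x)$ for every vertex $x$ of $\Gamma_\beta$. This gives a connected subgraph of $\Gamma$ with at most $CM^2D\leq CD^3$ edges. By Claim~\ref{c:wall}, it contains $\partial\Delta$ and $f(\Z^2)\cap\Delta$. So it has a subforest $E\subseteq\Delta$ which contains $f(\Z^2)\cap\Delta$ and each of whose components meets $\partial\Delta$ in exactly one vertex.

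Choose a short closed segment $I\subseteq\partial\Delta$ which misses $\phi_1(\Gamma)$ and $\frac12\Z^2$. Then $T:=E\cup\overline{\partial\Delta\setminus I}$ is a tree. Let $\Delta'$ be the set of points of $\Delta$ within $\ell_\infty$-distance $\eta$ of $T$. For small $\eta>0$ this is a disc satisfying (a). The sides of tiles meet it in one short crosscut at the midpoint of each edge of $\Gamma$ contained in $E\cup\partial\Delta$. Each side meets exactly one edge of $\Gamma$, and each edge lies in at most two cells. This proves (b).

The boundary of $\Delta'$ is obtained from $\partial\Delta$ by replacing a subsegment $I'\subseteq I$ with a crosscut $\kappa$ of $\Delta$. Let $\kappa_0$ be a crosscut with the same endpoints, so close to $I'$ that the disc between them misses $\phi_1(\Gamma)$. The homeomorphism from (S) which takes $\kappa_0$ to $\kappa$ verifies (c).
\end{proof}

In each cell, first apply the homeomorphism of Claim~\ref{c:thin}(c). Then apply Lemma~\ref{l:redraw} in $\Delta'$, taking for $\mc S$ the crosscuts from Claim~\ref{c:thin}(b) and sending the vertex corresponding to $x$ to $f(x)$. This is possible by Claims~\ref{c:route} and~\ref{c:thin}(a). Extend the latter homeomorphism by the identity on $\Delta\setminus\Delta'$. Both modifications fix $\Lambda$, so together they turn $\phi_1$ into a PL homeomorphism $\phi$ of $\R^2$ extending $f$.

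The set $\phi(\Gamma)$ lies in the union of the discs $\Delta'$. It avoids the corners of tiles and meets their sides only in crossings. The image of an edge of $\Gamma$ is cut by $\Lambda$ into at most $k+1$ pieces. Each piece crosses each of at most $CD^3$ crosscuts at most $17$ times, so the edge has at most $CD^3$ crossings in all. By tameness, a cell meets the images of at most $CM^2$ edges. So a side of a tile contains at most $2\cdot17(k+1)\cdot CM^2\leq CD^2$ crossings.
\end{proof}

\section{From drawings to bilipschitz mappings.}\label{s:straight}
The remaining step towards Theorem~\ref{t:plane} is to give a drawing good geometry.
\restatestraight*
\begin{proof}
We may assume that $A$ and $B$ are positive integers. Put $N:=B+1$ and divide each side of a tile into $N$ equal parts. Choose a PL homeomorphism of each side which fixes its ends and moves all its crossings to division points. Extend these mappings to the tiles by coning from the centres. After composing $\phi$ with the result, we may assume that all crossings are division points.

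Fix a tile $T$ with centre $z$. We write $(t,u)\in[0,1]\times\partial T$ for the point $z+t(u-z)$. The set $\phi(\Gamma)\cap T$ consists of at most $2B$ disjoint crosscuts and, if $z\in\phi(\Z^2)$, one star with centre $z$ and four legs. Let $o:=z$ if the star is present, and otherwise let $o$ be any interior point of $T$ not on $\phi(\Gamma)$. Each crosscut $\sigma$ separates an arc $I_\sigma\subseteq\partial T$ from $o$. These arcs are pairwise nested or disjoint, and none of them contains the end of a leg.

Let $j(\sigma)$ be the number of crosscuts $\sigma'$ with $I_{\sigma'}\subseteq I_\sigma$, and put $t_\sigma:=1-j(\sigma)/(4N)>\frac12$. Replace $\sigma$ by the crosscut
\[
\bigl([t_\sigma,1]\times\{\text{endpoints of }I_\sigma\}\bigr)\cup\bigl(\{t_\sigma\}\times I_\sigma\bigr),
\]
and each leg by the straight segment with the same ends. If $I_{\sigma'}\subsetneq I_\sigma$, then $t_{\sigma'}>t_\sigma$. Hence the new crosscuts and star are pairwise disjoint. By (S), the replacement is realised by a homeomorphism of $T$ which fixes $\partial T$, and fixes $z$ if the star is present. Doing this in all tiles, we obtain a homeomorphism $\phi'$ of $\R^2$ with $\phi'=\phi$ on $\Z^2$.

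For each edge $e$ of $\Gamma$, the arc $\phi'(e)$ consists of at most $A+1$ pieces of length at most $5$, and it joins distinct points of $\Z^2$. So its length lies in $[1,10A]$. Let $\psi\colon\Gamma\to\phi'(\Gamma)$ agree with $\phi'$ on $\Z^2$ and traverse each arc $\phi'(e)$ at constant speed.

\begin{claim}
For every unit square $Q$ with corners in $\Z^2$, the mapping $\psi|_{\partial Q}$ is $CA$-Lipschitz and its inverse is $CB$-Lipschitz.
\end{claim}
\begin{proof}
The first assertion follows from the upper bound on the speed. For the second, consider in every tile the squares $\{1-j/(4N)\}\times\partial T$, $0\leq j\leq2N$, and the segments $[0,1]\times\{u\}$, where $u$ is a division point or a corner. They form a straight-line plane graph $W$, whose vertices are their intersection points, and $\phi'(\Gamma)$ is a union of edges of $W$.

On $[\frac12,1]\times\partial T$ our coordinates are $C$-bilipschitz, and $W$ is a rectangular grid in them, with both spacings comparable to $1/N$. The other edges of $W$ in $T$ are the spokes $[0,\frac12]\times\{u\}$, which meet at $z$ at angles at least $c/N$. Consequently, two distinct edges of $W$ either are at distance at least $c/N$, or share an endpoint and make an angle at least $c/N$ there.

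Let $a,b\in\partial Q$, and choose edges of $W$ in $\phi'(\Gamma)$ containing $\psi(a)$ and $\psi(b)$. If these edges are disjoint, then
\[
\norm{a-b}\leq\sqrt2\leq CN\norm{\psi(a)-\psi(b)}.
\]
Otherwise they contain a path from $\psi(a)$ to $\psi(b)$ of length at most $CN\norm{\psi(a)-\psi(b)}$. Since the speed of $\psi$ is at least $1$, this length also bounds $\norm{a-b}$.
\end{proof}
By the claim, $\sqrt{B/A}\,\psi|_{\partial Q}$ is $C\sqrt{AB}$-bilipschitz. Apply Theorem~\ref{t:kovalev} and undo the scaling. We obtain an extension $F_Q\colon Q\to\R^2$ of $\psi|_{\partial Q}$ with $\lip(F_Q)\leq CA$ and $\lip(F_Q^{-1})\leq CB$. Its image is the disc bounded by $\psi(\partial Q)$, which is $\phi'(Q)$. Therefore the mappings $F_Q$ combine to a bijection $F$ of $\R^2$. Lemma~\ref{l:glue}, applied to $F$ with the squares $Q$ and to $F^{-1}$ with the discs $\phi'(Q)$, completes the proof.
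\end{proof}

\section{A cubic lower bound.}\label{s:lower}
The last result is a discrete form of the obstruction from the introduction. The boundary of a large cube stays almost fixed, while its centre is carried far outside.
\restatelower*
\begin{proof}
For $L<20$ take $f(x)=Lx$. Now let $L\geq20$ and $m:=\lfloor L^2/65\rfloor$, so that $m\geq L^2/80$. For $x=(x_1,x')\in\Z\times\Z^{d-1}$ put
\[
\tau(x):=3\max\{0,m-\norm x_\infty\},\qquad
\omega(x):=\begin{cases}0&\text{if }x_1\leq\norm{x'}_\infty,\\ 1/3&\text{if }\norm{x'}_\infty<x_1<m,\\ 2/3&\text{otherwise,}\end{cases}
\]
and $\psi(x):=x+(\tau(x)+\omega(x))e_1$.

For fixed $x'$, the integer-valued function $x_1\mapsto x_1+\tau(x)$ is strictly monotone on each of the three ranges in the definition of $\omega$. So $\psi$ is injective, and its image is $\frac13$-separated. For distinct $x,y\in\Z^d$ we obtain
\begin{align*}
\norm{\psi(x)-\psi(y)}&\leq4\norm{x-y}+\tfrac23\leq5\norm{x-y},\\
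\norm{x-y}&\leq\norm{\psi(x)-\psi(y)}+3m+1\leq13m\norm{\psi(x)-\psi(y)}.
\end{align*}
Since $65m\leq L^2$, the mapping $f:=\frac L5\psi$ is $L$-bilipschitz.

Let $F$ be a continuous injective extension of $f$, and put $\Psi:=\frac5LF$ and $\lambda:=\lip(\Psi)$. Clearly $\lambda\geq1$. Let $Q:=[-m,m]^d$. Every $a\in\partial Q$ is within $\sqrt d/2$ of a lattice point of $\partial Q$, and $\psi$ moves such a point by at most $2/3$. Hence
\[
\norm{\Psi(a)-a}\leq\lambda\sqrt d+\tfrac23\qquad\text{for all }a\in\partial Q.
\]
The point $\Psi(0)=3me_1$ is at distance $2m$ from $Q$. If $\lambda\sqrt d+\frac23<2m$, then the straight-line homotopy from $\Psi|_{\partial Q}$ to the inclusion avoids $\Psi(0)$, so $\Psi|_{\partial Q}$ has degree $0$ about $\Psi(0)$. This is impossible, since for a continuous injection of $Q$ that degree is $\pm1$. Therefore $\lambda\geq m/\sqrt d$, and
\[
\lip(F)\geq\frac{Lm}{5\sqrt d}\geq\frac{L^3}{400\sqrt d}.\qedhere
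\]
\end{proof}

\end{document}
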